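\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\om}{\omega}
\newcommand{\Res}{\mathop{\rm Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\bn}{\mathbf n}

\begin{document}
\begin{center}
{\Large\bf Quantization of curves in ruled Poisson surfaces\\ from topological recursion}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

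\noindent{\bf Abstract:} We show that non-perturbative topological recursion quantizes every immersed curve, of any genus, degree and ramification, in any $\PP$-bundle with a holomorphic Poisson structure. Depending on that structure, the quantum curve is a differential, difference, $q$-difference, Wilson, Askey--Wilson or elliptic difference equation. Its singularities are those of the classical curve. Over $\PP$ we obtain a rational Lax matrix and a formula for its discrete isomonodromic deformations. This gives formal solutions of the elliptic Painlev\'e equation and of the elliptic Garnier system.

\tableofcontents

\section{Introduction}

The topological recursion \cite{EO} attaches differentials $\om_{h,n}$ to an algebraic curve. For $y^2=x$, their integrals assemble into the WKB expansion of a solution of the Airy equation. The quantum curve problem asks whether one always obtains a solution of a linear equation whose classical limit is the given curve and whose singularities are prescribed by it.

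Bouchard and Eynard \cite{BE} proved this for a large class of genus zero curves. In positive genus the wave function must be completed by theta functions \cite{EM,BoE}. Iwaki \cite{Iw} treated the Weierstrass curve. Marchal and Orantin \cite[Theorem 5.1]{MO} extended his result to hyper-elliptic curves and deduced two-parameter solutions of the six Painlev\'e equations; an independent proof of the quantum curve is in \cite{EG}. The most general result known to us, \cite{EGMO}, covers admissible simply ramified covers of $\PP$ of any degree. It leaves open other base curves and logarithmic singularities. For $q$-difference equations in positive genus, Guo and Zhang \cite{GZ} treat genus one mirror curves, and Hock and Shadrin \cite{HS} the $A$-polynomial of the figure eight knot.

All these curves lie in $T^*\PP$ or $(\mathbb C^*)^2$. The recursion, however, makes sense in any foliated symplectic surface \cite{KS,CNST}. Moreover, Rains \cite{R1,R2} has shown that linear differential and difference equations of all the classical types correspond to sheaves on ruled Poisson surfaces. At the top of this hierarchy stand the symmetric elliptic difference equations, which govern Sakai's elliptic Painlev\'e equation \cite{Sa}. We prove the quantum curve statement for all these types at once.

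In Section \ref{sec-surf}, we put the Poisson structure in the form $(1-\delta(x)u^2/4)\,\nu(x)\,\partial_x\wedge\partial_u$. It determines a mean operator $\sM$ and a divided difference operator $\sS$, which are $1$ and $\hbar\nu\partial_x$ when $\delta=0$. Section \ref{sec-TR} sets up the recursion and its wave functions.

Our main result, Theorem \ref{th-main}, states that near every point of the base the matrix $\Psi$ of wave functions satisfies
\[
\sS\Psi=\beta\alpha^{-1}\,\sM\Psi ,
\]
with $\alpha,\beta$ holomorphic to all orders in $\hbar$. At $\hbar=0$, the equation $\det(\beta-u\alpha)=0$ defines the classical curve. The singular points of the system receive no $\hbar$-corrections, and none appears at the turning points. The Lax form of the theorem of \cite{MO} is the case of a double cover of $\PP$ with $\delta=0$.

Section \ref{sec-Lax} gives the global form over $\PP$ and shows, for generic curves, that every quantization arises from the recursion. Section \ref{sec-iso} solves the discrete isomonodromic deformations, and Section \ref{sec-ex} contains examples. Degenerate ramification is treated in Appendix \ref{app}.

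The proof uses the KP integrability and the generalized recursion of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin \cite{A2,A3}, and our source terms are modelled on their logarithmic recursion \cite{A1}. Two of our steps appear in \cite{HS} for the figure eight knot: deriving a regular local differential equation from determinantal identities and loop equations, and passing between it and a difference equation. Writing a difference equation through a matrix on the anticanonical curve is due to Rains.

All results are formal in $\hbar$. We do not treat non-immersed points on the horizontal part of the anticanonical curve, nor K3 and abelian surfaces.

\section{Ruled Poisson surfaces and difference operators}\label{sec-surf}

\subsection{Normal form}

Let $x:X\to C$ be a $\PP$-bundle over a compact Riemann surface, with a non-zero holomorphic bivector whose zero divisor is $D$. Locally, the bivector is $\nu(x)\partial_x$ wedged with a nowhere zero family of elements of $\mathfrak{sl}_2$ acting on the fibres. A non-zero traceless $2\times2$ matrix has a cyclic vector. Hence there is a fibre coordinate $u$ in which the bivector is
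\begin{equation}
\big(1-\tfrac14\delta(x)u^2\big)\,\xi\wedge\partial_u,\qquad \xi=\nu(x)\partial_x .
\end{equation}
We call this a \emph{normal chart}. The divisor $D$ has a vertical part $\nu=0$ and a horizontal part $u^{-2}=\delta/4$. Define
\begin{equation}
Y=\frac{1+u\sqrt\delta/2}{1-u\sqrt\delta/2},\qquad y=\frac{\log Y}{\sqrt\delta},\qquad \zeta=\int\frac{dx}{\nu\sqrt\delta},
\end{equation}
with $y=u$ where $\delta=0$. Off $D$, the function $y$ has local holomorphic branches and the bivector is $\xi\wedge\partial_y$. Two normal charts differ by a change of $x$, a rescaling $(\xi,u,\delta)\mapsto(c\xi,cu,\delta/c^2)$ by a unit $c(x)$, and a holomorphic translation $y\mapsto y+f(x)$.

The tensor $\delta\xi^2$ is a global section of $T_C^{\otimes2}$. Up to a constant factor and a choice of $x$, this leaves seven cases.
\begin{center}
\begin{tabular}{llll}
$C$ & $\delta\nu^2$ & $x$ & type of equation\\ \hline
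any & $0$ & & differential\\
$\PP$ & $1$ & $\zeta$ & difference\\
$\PP$ & $x^2$ & $e^\zeta$ & $q$-difference\\
$\PP$ & $x$ & $\zeta^2/4$ & Wilson\\
$\PP$ & $x^2-1$ & $\cosh\zeta$ & Askey--Wilson\\
$\PP$ & $4x^3-g_2x-g_3$ & $\wp(\zeta)$ & symmetric elliptic\\
elliptic & $1$ & $\zeta$ & elliptic
\end{tabular}
\end{center}

\subsection{Operators}

Adjoin to the holomorphic functions of $x$ an element $\iota$ with $\iota^2=\delta/4$. The ring $\cO[\iota]$ is the ring of functions on the horizontal part of $D$, with $\iota=-1/u$. Extend $\iota\xi$ to a derivation of it by $(\iota\xi)(\iota)=\xi(\delta)/8$. Then $\sT=\exp(\hbar\iota\xi)$ is multiplicative. On functions of $x$ it reads
\begin{equation}
\sT=\sM+\iota\sS,\qquad \sM=\cosh\frac{\hbar\partial}{2},\qquad \sS=\frac2{\sqrt\delta}\sinh\frac{\hbar\partial}{2},\qquad \partial=\sqrt\delta\,\xi .
\end{equation}
Since $\partial^2=\delta\xi^2+\frac12\xi(\delta)\xi$, the operators $\sM$ and $\sS$ are series in $\hbar\xi$ with holomorphic coefficients. Where $\nu\delta\neq0$, the substitutions $\iota=\pm\sqrt\delta/2$ turn $\sT$ into the shifts $\zeta\mapsto\zeta\pm\hbar/2$.

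On WKB expressions we set $\sT(e^{S/\hbar}f)=e^{S/\hbar}e^{(\sT S-S)/\hbar}\,\sT f$. If $\xi S=y$, then at leading order $\sT$ multiplies by
\begin{equation}\label{eq-symbol}
e^{\iota y}=\cosh(y\sqrt\delta/2)\,(1+\iota u).
\end{equation}

\section{Topological recursion and wave functions}\label{sec-TR}

\subsection{Initial data}

\begin{definition}
\emph{Admissible initial data} consist of:
\begin{itemize}
\item a compact connected Riemann surface $\Sigma$ of genus $g$, with a Torelli marking $(\mathcal A_j,\mathcal B_j)$;
\item a holomorphic map $\Sigma\to X$ that is an immersion outside the vertical part of $D$, and whose image lies neither in $D$ nor in a fibre;
\item a vector $v\in\mathbb C^g$ with $\theta(v)\ne0$.
\end{itemize}
A point $a\in\Sigma$ is \emph{free} if $x$ is unramified at $a$ or if $\nu(x(a))=0$. The other points form a finite set $\cR$. The data are \emph{simple} if $\cR$ consists of simple ramification points lying off $D$.
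\end{definition}

Let $d$ be the degree of $x:\Sigma\to C$. We write $\varpi$ for the vector of normalized holomorphic differentials, $\tau$ for the period matrix, $\theta$ for the Riemann theta function, $E$ for the prime form and $B$ for the normalized Bergman kernel. Set $\om_{0,1}=y\,dx/\nu$ and $\om_{0,2}=B$.

Write $\frac{s/2}{\sinh(s/2)}=\sum_h b_hs^{2h}$ and define, in each normal chart,
\begin{equation}
F=\sum_{h\ge1}b_h\hbar^{2h-1}\partial^{2h-1}\log Y,\qquad \chi=\exp\Big(\frac1\hbar\int\om_{0,1}+F\Big).
\end{equation}
We have $\partial\log Y=(\delta\,\xi u+\frac12\xi(\delta)u)/(1-\delta u^2/4)$. So the coefficients of $F$ are meromorphic on $\Sigma$, with poles only on $\cR$ and on $D$, and they vanish if $\delta\equiv0$. By construction $2\sinh(\hbar\partial/2)\log\chi=\log Y$, which gives
\begin{equation}\label{eq-chi}
\sT\chi=(1+\iota u)\,\sM\chi .
\end{equation}
For $\delta\equiv0$ this identity is just $\hbar\xi\chi=u\chi$.

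The \emph{source} $\eta_h$, for $h\geq 1$, is the differential with zero $\mathcal A$-periods whose poles are at free points only, with the same polar parts there as $b_h\,d(\partial^{2h-1}\log Y)$.

\subsection{Topological recursion}

For simple data and $2h-2+n>0$, define
\begin{multline}\label{eq-TR}
\om_{h,n}(z_1,J)=\mathbf 1_{n=1}\,\eta_h(z_1)+\sum_{a\in\cR}\Res_{z\to a}\frac{\int_{\sigma(z)}^zB(z_1,\cdot)}{2(\om_{0,1}(z)-\om_{0,1}(\sigma(z)))}\\
\times\Big[\om_{h-1,n+1}(z,\sigma(z),J)+\sum{}'\,\om_{h_1,|I_1|+1}(z,I_1)\,\om_{h_2,|I_2|+1}(\sigma(z),I_2)\Big].
\end{multline}
Here $\sigma$ is the local involution, and the sum runs over $h_1+h_2=h$ and $I_1\sqcup I_2=J$, omitting the terms containing $\om_{0,1}$. A change of normal chart adds a function of $x$ to $y$ and a holomorphic function of $x$ to $F$, so it does not affect \eqref{eq-TR}.

For data that are not simple, the $\om_{h,n}$ are defined as limits of \eqref{eq-TR}. Proposition \ref{prop-limit} shows that these limits exist.

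\subsection{Non-perturbative wave functions}

Let $\lambda$ be a linear functional on differentials, made of path integrals and residues away from $\cR$. Put
\begin{gather}
Z(\lambda)=\sum_{k\in\mathbb Z^g}\exp\Big(\pi i\,k\cdot\tau k+2\pi i\,k\cdot(v+\lambda\varpi)+\!\!\sum_{\substack{n\ge1\\2h-2+n>0}}\!\!\frac{\hbar^{2h-2+n}}{n!}\big(\lambda+k\cdot{\textstyle\oint_{\mathcal B}}\big)^{\otimes n}\om_{h,n}\Big),\\
K_\lambda(z,q)=e^{\int_q^z\lambda B}\,\frac{Z(\lambda+\int_q^z)}{E(z,q)\,Z(\lambda)},\qquad K=K_0 .
\end{gather}
These are power series in $\hbar$ whose coefficients involve derivatives of $\theta$. They are the discrete Fourier transforms of \cite{EM,BoE,MO}, with the argument $v$ of the theta function kept as an independent parameter.

At $\hbar=0$, $K$ is the Szeg\H{o} kernel $\theta(v+\int_q^z\varpi)/(\theta(v)E(z,q))$. It is a section in $z$ of a line bundle $\cL$ of degree $g-1$ with $H^0(\cL)=0$, and a section in $q$ of $K_\Sigma\otimes\cL^{-1}$. Shifting the summation index $k$ shows that all coefficients of $K$ are sections of these same bundles.

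For $q$ outside $\cR$ and $D$, the \emph{wave function} based at $q$ is
\begin{equation}
\psi_q(z)=\exp\Big(\frac1\hbar\int^z\om_{0,1}\Big)\frac{K(z,q)}{\sqrt{dx(z)}} .
\end{equation}

\subsection{Properties}

Here the data are simple. Only the germs of $(x,u)$ at $\cR$ and at the sources are used. For a functional $\mu$ as above, define
\begin{equation}\label{eq-w}
\begin{aligned}
w_1(z)\,dx&=\sum_{h,n\ge0}\frac{\hbar^{2h-1+n}}{n!}\mu^{\otimes n}\om_{h,n+1}(z,\cdot),\\
w_2(z,z')\,dx\,dx'&=\sum_{h,n\ge0}\frac{\hbar^{2h+n}}{n!}\mu^{\otimes n}\om_{h,n+2}(z,z',\cdot)-\frac{dx\,dx'}{(x-x')^2}.
\end{aligned}
\end{equation}
Let $\Tr$ be the sum over the two sheets at $a\in\cR$. The linear and quadratic loop equations say that
\begin{equation}\label{eq-loop}
\Tr w_1(z)\quad\text{and}\quad\Tr\big(w_1(z)^2+w_2(z,z)\big)\quad\text{are holomorphic at }x(a).
\end{equation}
Conversely, these equations, the prescribed poles outside $\cR$ and the vanishing of the $\mathcal A$-periods imply \eqref{eq-TR} \cite{EO,BEO}.

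\begin{lemma}\label{lem-shift}
Let $I$ be a set of free points, and let $\om^I_{h,n}$ be defined with the sources at $I$ omitted. With $\lambda_I=-\sum_{a\in I}\Res_aF\,(\cdot)$, one has
\[
\sum_h\hbar^{2h-2+n}\om_{h,n}=\sum_{h,m}\frac{\hbar^{2h-2+n+m}}{m!}\lambda_I^{\otimes m}\om^I_{h,n+m}.
\]
In particular $K=K^\circ_{\lambda_0}$, where $\circ$ means that all sources are omitted and $\lambda_0$ is the corresponding functional.
\end{lemma}
\begin{proof}
The right side has the required periods and poles, because $\lambda_IB$ is the sum of the omitted source terms. It satisfies the loop equations by \eqref{eq-loop} for $\mu+\lambda_I$. The last assertion follows on substituting into $Z$ and using $\oint_{\mathcal B}B=2\pi i\varpi$.
\end{proof}

\begin{lemma}\label{lem-Fay}
For every $\lambda$ and $\gamma=\int_{q'}^{z'}$, one has
\begin{equation}\label{eq-Fay}
K^\circ_\lambda(z,q')\,K^\circ_\lambda(z',q)=K^\circ_\lambda(z',q')\big[K^\circ_\lambda(z,q)-K^\circ_{\lambda+\gamma}(z,q)\big].
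\end{equation}
\end{lemma}
\begin{proof}
We use the main theorem of \cite{A3}, reproved in \cite{A4}. It concerns the recursion for two meromorphic differentials on $\Sigma$, with residues taken at a chosen set of key points. It states that, for $\gamma_i=\int_{q_i}^{z_i}$,
\[
\frac{Z^\circ(\sum_i\gamma_i)}{Z^\circ(0)}\,\frac{\prod_{i<j}e^{\gamma_i\gamma_jB}}{\prod_iE(z_i,q_i)}=\det K^\circ(z_i,q_j).
\]
Each of our correlators depends on finite jets of $\int dx/\nu$ and $y$ at $\cR$. These jets can be matched by global meromorphic functions, so the theorem applies with key points $\cR$. (It is stated there with a theta characteristic, which amounts to shifting $v$ and adding a fixed $\mathcal B$-period to all the functionals.)

Sylvester's determinant identity then gives \eqref{eq-Fay} when $\lambda$ is a sum of path integrals. Clear the denominators in \eqref{eq-Fay} and remove the common factor $\exp((\int_q^z+\gamma)\lambda B)$. Each coefficient of $\hbar$ becomes an entire function of the restriction of $\lambda$ to a finite-dimensional space of differentials. Sums of path integrals fill an open set of such restrictions, so the identity holds for all $\lambda$.
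\end{proof}

\section{The quantum curve}

\subsection{Definitions and main theorem}

Fix $x_0\in C$ and a normal chart around it. Let $z_1(x),\dots,z_d(x)$ be the preimages of a nearby point $x$. We call $\Psi=(\psi_{q_j}(z_i(x)))_{j,i}$ a \emph{frame at $x_0$} if the $q_j$ are not above $x_0$ and their Szeg\H{o} kernels form a basis of the stalk $(x_*\cL)_{x_0}$.

Frames exist, because the Szeg\H{o} kernels span all jets of $\cL$ at any finite set of points. Indeed, applying a non-zero functional on jets to the kernel gives a section in $q$ with a non-zero polar part. Set
\begin{equation}
L=(\sS\Psi)(\sM\Psi)^{-1}.
\end{equation}
Changing the branch of $y$ multiplies a column of $\Psi$ by a power of $e^{2\pi i\zeta/\hbar}$, on which $\sT$ acts by a sign. So $L$ depends neither on branches nor on the order of the sheets. By \eqref{eq-symbol}, $L|_{\hbar=0}$ is the matrix of multiplication by $u$ on $x_*\cL$. From now on, ``holomorphic'' means that all coefficients of $\hbar$ are holomorphic on a common disc.

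\begin{definition}
A square matrix $\Psi$ of wave functions is \emph{regular at $x_0$} if
\[
\sT\Psi=\Lambda\Phi,\qquad\Lambda=\alpha+\iota\beta,
\]
where $\alpha,\beta,\Phi$ do not involve $\iota$, the matrices $\alpha,\beta$ are holomorphic at $x_0$, and
\begin{itemize}
\item[(a)] $\binom\alpha\beta$ has maximal rank at $x=x_0$, $\hbar=0$;
\item[(b)] $\det\Lambda$ is the product of $\det\Lambda|_{\hbar=0}$ and a unit of $\cO[\iota][[\hbar]]$.
\end{itemize}
\end{definition}

\begin{theorem}[Quantum curve]\label{th-main}
For any admissible initial data and any $x_0\in C$, every frame at $x_0$ is regular at $x_0$. Thus $\sS\Psi=\beta\alpha^{-1}\sM\Psi$, and at $\hbar=0$ the function $\det(\beta-u\alpha)$ is a local equation of the image cycle of $\Sigma$. Every $\psi_q$ with $x(q)\neq x_0$ is a combination of the rows of $\Psi$ with holomorphic coefficients.
\end{theorem}

Where $\nu\delta\ne0$, the quantum curve is the difference equation
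\begin{equation}\label{eq-A}
\Psi(\zeta+\tfrac\hbar2)=A(\zeta)\Psi(\zeta-\tfrac\hbar2),\qquad A=(\alpha+\tfrac12\sqrt\delta\,\beta)(\alpha-\tfrac12\sqrt\delta\,\beta)^{-1}.
\end{equation}
For $\delta\equiv0$ it is $\hbar\nu\partial_x\Psi=\beta\alpha^{-1}\Psi$. In all cases its singularities are the zeros of $\nu$ and of $\det\Lambda$. By (b), the latter are exactly the intersections of $\Sigma$ with the horizontal part of $D$, with their multiplicities. By the last assertion of the theorem, two frames differ by a holomorphic gauge transformation.

\subsection{Proof of the theorem}

\begin{lemma}\label{lem-res}
Suppose that the rows of $\Psi$ reduce at $\hbar=0$ to a basis of the direct image of $\cL$ on the sheets considered. Let $\kappa\in\mathbb C$ differ from the values of $u$ above $x_0$. A factorization satisfying (a) exists if and only if $\varrho=(L-\kappa)^{-1}$ is holomorphic at $x_0$. In that case $\Lambda$ equals $\varrho+\iota(1+\kappa\varrho)$ up to a holomorphic invertible right factor free of $\iota$.
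\end{lemma}
\begin{proof}
At $\hbar=0$, $\varrho$ is multiplication by $1/(u-\kappa)$, which is holomorphic. Any factorization satisfies $\binom\alpha\beta=\binom{\varrho}{1+\kappa\varrho}(\beta-\kappa\alpha)$. So (a) forces $\beta-\kappa\alpha$ to be invertible, and then $\varrho$ is holomorphic. For the converse take $\Phi=(\sS-\kappa\sM)\Psi$.
\end{proof}

In particular, $\det(\beta-u\alpha)|_{\hbar=0}$ is a unit times $\prod_i(u(z_i)-u)/(u(z_i)-\kappa)$, as the theorem claims.

Let $a\in\Sigma$ have ramification index $r$. A \emph{block at $a$} is an $r\times r$ matrix $\Psi_a$ of WKB expressions on the sheets through $a$ with three properties:
\begin{itemize}
\item it is regular at $x(a)$;
\item its rows reduce at $\hbar=0$, without the exponential, to a basis of $\cL_a$ over $\cO_{x(a)}$;
\item on these sheets, every $\psi_q$ with $q\ne a$ is a holomorphic combination of its rows.
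\end{itemize}

\begin{lemma}\label{lem-free}
Every free point has a block.
\end{lemma}
\begin{proof}
Write $x-x(a)=t^r$ and $c=(1-r)/2$. The only term of $K(z,q)$ that is singular at $z=a$ is the exponential of the integrated sources. Hence $e^{-F}K$ is holomorphic at $a$ and $\psi_q\in\chi\,t^c\,\cO_a[[\hbar]]$. Take the rows of $\Psi_a$ to be $\chi t^{c+j}$, $0\le j<r$.

Since $r=1$ or $\nu(x(a))=0$, the vector field $\xi$ preserves $t^c\cO_a$, and so do $\sM$ and $\sS$. Let $\varphi=1$ if $u(a)$ is finite and $\varphi=1/u$ otherwise. By \eqref{eq-chi},
\[
\sT(\chi t^{c+j})=\big[(\varphi+\iota\varphi u)\,t^{-c}\,\sT t^{c+j}\big]\cdot\varphi^{-1}t^c\,\sM\chi .
\]
The bracket lies in $\cO_a[\iota][[\hbar]]$. Expanding it in the basis $1,t,\dots,t^{r-1}$ gives $\sT\Psi_a=\Lambda\Phi$, where $\Phi$ has rows $\varphi^{-1}t^{c+j}\sM\chi$. At $\hbar=0$, $\Lambda$ is multiplication by $\varphi+\iota\varphi u$. One of $\varphi$ and $\varphi u$ equals $1$, so (a) holds.

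The determinant of the $t^{c+j}$ over the $r$ sheets is constant. Since $\sT$ is multiplicative, taking determinants gives $\det\Lambda=\prod_{\rm sheets}(\varphi+\iota\varphi u)$. This is independent of $\hbar$, so (b) holds.
\end{proof}

\begin{lemma}\label{lem-turn}
For simple data, every $a\in\cR$ has a block. The same holds for the wave functions built from any $K^\circ_\lambda$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem-shift} it suffices to treat $K_\lambda^\circ$. Put
\[
\widehat K_\lambda(z,q)=\exp\Big(\frac1\hbar\int_q^z\om_{0,1}\Big)\frac{K^\circ_\lambda(z,q)}{\sqrt{dx(z)dx(q)}} .
\]
Let $z,q$ lie on the same sheet near $a$, and let $s=x(z)-x(q)$. Let $c_k$ be the $k$-th term of $Z^\circ(\lambda)$, and let $w_1,w_2$ be given by \eqref{eq-w} for $\om^\circ_{h,n}$ and $\mu=\lambda+k\cdot\oint_{\mathcal B}$. The prime form satisfies
\[
\frac1{E(z,q)\sqrt{dx(z)dx(q)}}=\frac1s\exp\frac12\int_q^z\!\!\int_q^z\Big(B-\frac{dx\,dx'}{(x-x')^2}\Big).
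\]
Therefore
\[
Z^\circ(\lambda)\widehat K_\lambda(z,q)=\sum_kc_k\Big[\frac1s+w_1(q)+\frac s2\big(\partial_xw_1(q)+w_1(q)^2+w_2(q,q)\big)+O(s^2)\Big].
\]
By \eqref{eq-loop}, the coefficients of $s^0$ and $s^1$ have holomorphic traces. The same is true with $\lambda+\int_{q'}^{z'}$ in place of $\lambda$, for a path away from $a$. By \eqref{eq-Fay}, $\widehat K_\lambda(z,q')\widehat K_\lambda(z',q)$ is a combination of these two expansions with constant coefficients. Setting $\psi^*_{z'}=e^{-\int\om_{0,1}/\hbar}K^\circ_\lambda(z',\cdot)/\sqrt{dx}$, we conclude that
\begin{equation}\label{eq-bil}
\Tr(\psi_{q'}\,\psi^*_{z'})\quad\text{and}\quad\Tr(\hbar\xi\psi_{q'}\cdot\psi^*_{z'})\quad\text{are holomorphic at }x(a).
\end{equation}

Choose two points $q'$ and two points $z'$ whose Szeg\H{o} kernels form bases of the stalks of $\cL$ and of $K_\Sigma\otimes\cL^{-1}$ at $a$ over $\cO_{x(a)}$. Let $\Psi_a$ and $\Psi_a^*$ be the resulting $2\times2$ matrices. By \eqref{eq-bil}, $\Psi_a(\Psi_a^*)^t$ is holomorphic. It is invertible, since at $\hbar=0$ it is the matrix of the perfect pairing $\Tr(\phi\phi^*/dx)$ between these stalks. Multiplying by $(\Psi_a^*)^t$ and using \eqref{eq-bil} again shows that each $\psi_q$ is a holomorphic combination of the rows of $\Psi_a$. It also shows that $\hbar\xi\Psi_a=N\Psi_a$ with $N$ holomorphic.

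Finally, let $\sT^p=\exp(p\hbar\iota\xi)$ for $0\le p\le1$. Then
\[
\frac{d}{dp}\sT^p\Psi_a=\sT^p(\iota N)\cdot\sT^p\Psi_a .
\]
Solving this linear equation order by order in $\hbar$ gives $\sT\Psi_a=\Lambda\Psi_a$, with $\Lambda$ a matrix over $\cO[\iota][[\hbar]]$ and $\Lambda\equiv\exp(\iota N)$ modulo $\hbar$. Thus $\Lambda$ is invertible, which implies (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Every point above $x_0$ has a block, by Lemmas \ref{lem-free} and \ref{lem-turn}, or by Lemma \ref{lem-deg} for data that are not simple. Hence $\Psi=G\bigoplus_a\Psi_a$ with $G$ holomorphic. At $\hbar=0$, $G$ is a change of basis of $x_*\cL$, so it is invertible. This proves the last assertion. Moreover,
\[
\sT\Psi=\sT(G)\Big(\bigoplus_a\Lambda_a\Big)\Big(\bigoplus_a\Phi_a\Big).
\]
The matrix $\sT(G)$ is invertible and congruent to $G$ modulo $\hbar$, so multiplying by it preserves (a) and (b).
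\end{proof}

\section{Lax representation}\label{sec-Lax}

Let $C=\PP$, and let $X$ be the projective completion of the line bundle $K_{\PP}\otimes\cO(\ell)$, $\ell\geq0$. Take polynomials $\nu$ and $\delta$ of degrees at most $\ell$ and $4-2\ell$. At infinity we use the normal chart $x'=1/x$, $u'=x'^{\ell-2}u$, $\xi'=x'^{\ell-2}\xi$. All six types over $\PP$ already occur for $\ell=0$. Let $m$ be the number of poles of $u$ on $\Sigma$, counted with multiplicity in these charts.

Choose a generic point $x_*$ with preimages $o_1,\dots,o_d$, and set
\begin{equation}\label{eq-Psi}
\Psi(x)=(x-x_*)\big(\psi_{o_j}(z_i(x))\big)_{j,i}.
\end{equation}

\begin{theorem}\label{th-Lax}
The matrix \eqref{eq-Psi} is regular at every point of $\PP$. There is $\Delta\in\mathbb C[[\hbar]][x]$ of degree at most $m$, non-zero at $\hbar=0$, such that $\Delta L$ is a polynomial matrix of degree at most $m+\ell-2$. The deformed spectral curve is
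\[
P=\Delta\det(u-L)=\sum_{j=0}^dP_j(x)u^{d-j},\qquad\deg P_j\le m+j(\ell-2),
\]
and $P^{\rm cl}=P|_{\hbar=0}$ is the equation of the classical curve. If $\ell=0$, one can normalize $\Delta$ so that
\begin{equation}\label{eq-P}
P=P^{\rm cl}+(1-\tfrac14\delta u^2)H,\qquad H=\sum_{j=0}^{d-2}H_j(x)u^{d-2-j},\quad \deg H_j\le m-4-2j,\quad H|_{\hbar=0}=0.
\end{equation}
\end{theorem}
\begin{proof}
Let $x_0\ne x_*$. If a combination of the Szeg\H{o} kernels based at the $o_j$ vanishes on the fibre of $x_0$, then its product with a function of divisor $[x_*]-[x_0]$ lies in $H^0(\cL)=0$. So these kernels form a basis at $x_0$. At $x_*$, the factor $x-x_*$ removes their poles and again gives a basis. At infinity, $(x-x_*)/\sqrt{dx}$ is a unit times $1/\sqrt{dx'}$. The proof of Theorem \ref{th-main} thus shows that $\Psi$ is regular everywhere.

By Weierstrass preparation and Lemma \ref{lem-res}, the local functions $\det\alpha$ define an effective divisor of degree $m$ on $\PP$ over $\mathbb C[[\hbar]]$. Let $\Delta$ be its equation. As $\Delta/\det\alpha$ is a local unit, $\Delta L$ and $P$ are holomorphic in each chart. This gives the bounds on the degrees.

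Let $\ell=0$. By (b), the quotient of $\Delta\det(1+\iota L)$ by its value at $\hbar=0$ is a global section of $\cO[\iota]=\cO\oplus K_{\PP}$. It is therefore a constant, which we absorb into $\Delta$. Then $u^{-d}(P-P^{\rm cl})$, a polynomial in $1/u$, vanishes at $1/u=-\iota$. Euclidean division by $u^{-2}-\delta/4$ gives \eqref{eq-P}.
\end{proof}

For a smooth curve, adjunction identifies the polynomials $H$ with the holomorphic differentials. So $(H,v)$ provides $2g$ parameters, and they suffice to reach every quantization.

\begin{corollary}\label{cor-all}
Let $\ell=0$, let the data be simple, and let $\Sigma$ be embedded in $X$. Let $L'$ agree with $L$ at $\hbar=0$ and have local factorizations $\beta\alpha^{-1}$ satisfying (a) and (b) at every point. Then there are unique series $H(\hbar)$ and $w(\hbar)$, vanishing at $\hbar=0$, with the following property: $L'$ is conjugate, by a matrix independent of $x$, to the Lax matrix produced by the curve $P^{\rm cl}+(1-\frac14\delta u^2)H(\hbar)=0$ and the argument $v+w(\hbar)$.
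\end{corollary}
\begin{proof}
By the previous proof, the spectral curve of $L'$ has the form \eqref{eq-P}. The cokernel of $\beta-u\alpha$ is a line bundle on it. The spectral correspondence \cite{Be,R1} identifies the conjugacy classes of such matrices with the deformations of this pair (curve, line bundle). They therefore have coordinates $(H,w)$, which we choose so that the recursion induces the identity at $\hbar=0$.

For small $H$ the curve remains smooth and simple, and it meets $D$ in the same divisor. Hence every coefficient of the Lax matrix is holomorphic in $(H,w)$. The recursion is then a map $(H,w)\mapsto(H,w)+O(\hbar)$, and such a map is invertible on formal series.
\end{proof}

\section{Isomonodromic deformations}\label{sec-iso}

Keep the setting of Section \ref{sec-Lax}, with simple data and $\delta\not\equiv0$. Let $a_i$ be the points with $x$ finite and $\nu\delta\ne0$ at which $\Sigma$ crosses $D$ transversally. At $a_i$, choose $\sqrt\delta$ so that $Y(a_i)=0$, and use $\zeta$ as a local coordinate vanishing at $a_i$. Let $a_i[s]$ be the formal point $\zeta=s\hbar$.

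For an integer vector $\bn$ with $\sum n_i=0$, let $\gamma_\bn$ denote integration along a chain with boundary
\[
\sum_{n_i<0}\sum_{l=1}^{-n_i}a_i[\tfrac12-l]-\sum_{n_i>0}\sum_{l=1}^{n_i}a_i[l-\tfrac12].
\]
Take $v$ generic, so that $\theta(v+\gamma_\bn\varpi)\ne0$ at $\hbar=0$ for all $\bn$. Define $\Psi^{(\bn)}$ by \eqref{eq-Psi}, with the kernel $K^\circ_{\lambda_0+\gamma_\bn}$ in place of $K$.

\begin{theorem}\label{th-iso}
One has $\Psi^{(\bn)}=G^{(\bn)}\Psi$, where $G^{(\bn)}$ is a rational matrix in $x$ over $\mathbb C[[\hbar]]$. Consequently,
\[
A^{(\bn)}(\zeta)=G^{(\bn)}(\zeta+\tfrac\hbar2)\,A(\zeta)\,G^{(\bn)}(\zeta-\tfrac\hbar2)^{-1}.
\]
At every point, $\Psi^{(\bn)}$ has a factorization satisfying (a). Its singular points are those of $\Psi$, with each $a_i$ moved to $a_i[n_i]$.
\end{theorem}
\begin{proof}
We compare blocks. At free points other than the $a_i$, the block of Lemma \ref{lem-free} is unchanged. At $a_i$, the factor $\exp\int^z\gamma_\bn B$ replaces the block $\chi$ by $\Gamma_i\chi$, where
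\[
\Gamma_i=\prod_{l=1}^{n_i}\big(\zeta-(l-\tfrac12)\hbar\big)^{-1}\quad(n_i\ge0),\qquad
\Gamma_i=\prod_{l=1}^{-n_i}\big(\zeta+(l-\tfrac12)\hbar\big)\quad(n_i<0).
\]
In both cases $\Gamma_i(\zeta+\frac\hbar2)/\Gamma_i(\zeta-\frac\hbar2)=(\zeta-n_i\hbar)/\zeta$. So the simple zero of $Y$ in the equation for $\chi$ moves to $\zeta=n_i\hbar$.

For $a\in\cR$, build $\gamma_\bn$ by adding one path $\gamma=\int_{q'}^{z'}$ at a time, with $z'$ and $q'$ near different points $a_i$. By \eqref{eq-Fay}, $K^\circ_{\lambda+\gamma}(\cdot,q)$ is a combination of $K^\circ_\lambda(\cdot,q)$ and $K^\circ_\lambda(\cdot,q')$ with constant coefficients. The factors $\exp\int^{z'}\lambda B$ and $\exp(-\int^{q'}\lambda B)$ cancel from this relation. Without them the kernels are holomorphic in $z'$ and $q'$ near the $a_i$, so \eqref{eq-Fay} and \eqref{eq-bil} remain valid at formal points. By Lemma \ref{lem-turn}, the block at $a$ is therefore unchanged.

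As in Theorem \ref{th-Lax}, the non-vanishing of $\theta$ makes $\Psi^{(\bn)}$ a holomorphic invertible matrix times the direct sum of its blocks, near every point. This proves the statements about (a) and the singular points.

The matrix $G^{(\bn)}=\Psi^{(\bn)}\Psi^{-1}$ is single-valued, since both kernels are sections of $\cL$. Locally it is a diagonal matrix with entries $1$ or $\Gamma_i$, multiplied on both sides by holomorphic invertible matrices. Its product with $\prod_{n_i>0}\prod_{l=1}^{n_i}(x-x(a_i[l-\frac12]))$ is thus a polynomial of bounded degree.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{Hyper-elliptic curves and differential equations}

Let $y^2dx^2$ be a quadratic differential as in \cite{MO}, with poles of order at most $2r_i$ at finite points $X_i$ and $2r_\infty$ at infinity. Take $\delta=0$, $\nu=\prod(x-X_i)^{r_i}$, $\ell=r_\infty+\sum r_i$ and $u=\nu y$. Then $m=0$ and there are no sources. Theorem \ref{th-Lax} gives $\hbar\nu\partial_x\Psi=L\Psi$ with $L$ polynomial of degree at most $\ell-2$.

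Eliminating the second row gives a second order equation whose other singularities are apparent and lie at the zeros of $L_{12}$. This is the quantum curve of \cite{MO}, with a generic base point in place of one at infinity.

\subsection{The elliptic Painlev\'e equation and Garnier system}

Take $\ell=0$, $\nu=1$, $\delta=4x^3-g_2x-g_3$ and $d=2$. A generic curve $P_0u^2+P_1u+P_2=0$ with degrees $m$, $m-2$, $m-4$ is hyper-elliptic of genus $g=m-3$. It crosses $D$ at $2g+6$ points. Its quantum curve is \eqref{eq-A} with
\[
A(\zeta)=\big(1+\tfrac12\wp'(\zeta)L(\wp(\zeta))\big)\big(1-\tfrac12\wp'(\zeta)L(\wp(\zeta))\big)^{-1},\qquad A(-\zeta)=A(\zeta)^{-1}.
\]
This is a symmetric elliptic difference equation of rank two with $2g+6$ pairs of singular points. The discrete isomonodromic deformations of such equations form the elliptic Garnier system, which for $g=1$ is Sakai's elliptic Painlev\'e equation \cite{OR,R2}. Theorem \ref{th-iso} solves these flows along the translations $\bn$. The solutions depend on the $2g$ parameters $(H,v)$. By Corollary \ref{cor-all}, they realize every formal initial condition with the given classical limit and singular points.

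\subsection{A cusp}

The immersion hypothesis cannot be dropped off $D$. For $\delta=0$, $\nu=1$, $x=t^2$ and $u=t^3+\varepsilon t$, formula \eqref{eq-TR} gives $\om_{0,3}=-\frac1{2\varepsilon}\prod_{i=1}^3dt_i/t_i^2$. This has no limit at the cusp $\varepsilon=0$.

\appendix
\section{Degenerate ramification points}\label{app}

We use the following properties of the generalized recursion \cite[Sections 2 and 5]{A2}. Let finitely many discs in $\Sigma$ carry a holomorphic differential $d\hat x$ and a meromorphic differential $d\hat y$ without zeros. Let both depend holomorphically on parameters, with the zeros of $d\hat x$ and the poles of $d\hat y$ staying away from the boundaries. Take all special points in the discs as key points.
\begin{itemize}
\item Outside the discs, the correlators are holomorphic in the parameters.
\item If the zeros of $d\hat x$ are simple and are not poles of $d\hat y$, the correlators are those of the logarithmic recursion \cite{A1}. They are given by \eqref{eq-TR} for $\om_{0,1}=\hat y\,d\hat x$, with sources at the simple poles of $d\hat y$. For residue $\pm1$, the source has the polar part of $b_h\,d(\partial_{\hat x}^{2h-1}\hat y)$.
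\end{itemize}

At $a\in\cR$ we have $dx=0$ and the curve is immersed. So $t=u-u(a)$, or $t=1/u$ if $u(a)=\infty$, is a local coordinate. On a disc around $a$, keep $u$ and replace $x$ by
\[
x_\varepsilon=x+\varepsilon_{a,0}+\varepsilon_{a,1}t .
\]
The surface $\Sigma$ and the kernel $B$ are unchanged. For generic small $\varepsilon$, the new ramification points are simple and lie off $D$. These local data are then simple, and \eqref{eq-TR} defines correlators $\om^\varepsilon_{h,n}$.

\begin{proposition}\label{prop-limit}
Outside the discs, the $\om^\varepsilon_{h,n}$ extend holomorphically to all small $\varepsilon$.
\end{proposition}
We define $\om_{h,n}$ as the value at $\varepsilon=0$. Since the discs can be shrunk, it has no singularities outside $\cR$ other than the sources. It has no residues and no $\mathcal A$-periods.

\begin{proof}
Call a ramification point \emph{bad} if $\delta\not\equiv0$ and it lies at $\delta=0$, $u=\infty$. A bad point near $a$ requires $t=0$ to be ramified and to lie above a zero of $\delta$, so $\varepsilon_{a,1}=\varepsilon_{a,0}=0$. Bad points thus occur only in codimension two. By Hartogs' theorem, it suffices to extend near a value $\varepsilon^*$ without bad points.

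Surround each ramification point of $x_{\varepsilon^*}$ by a small disc. If $\delta\neq0$ at its centre, use $(\hat x,\hat y)=(\zeta,\log Y)$. Otherwise use $(\int dx/\nu,\,y)$. At the centre, $dx_{\varepsilon^*}=0$ and $t$ is a local coordinate, so $d\hat y$ has no zero in the disc. There are three possibilities:
\begin{itemize}
\item the centre is off $D$, and $d\hat y$ is holomorphic;
\item the centre is on $D$ with $\delta\ne0$, and $d\hat y$ has one simple pole, of residue $\pm1$;
\item the centre is on $D$ with $\delta\equiv0$, and $d\hat y$ has one double pole, which carries no source.
\end{itemize}
By the quoted results, the correlators defined with only the sources inside these small discs are holomorphic near $\varepsilon^*$. Lemma \ref{lem-shift} restores the other sources. The functional $\lambda_I$ that it uses integrates against $F_\varepsilon$ along fixed contours, so it is holomorphic in $\varepsilon$ too.
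\end{proof}

When no point of $\cR$ is bad, the proof also shows that $\om_{h,n}$ is computed by the generalized recursion, with the sources at the free points added by Lemma \ref{lem-shift}.

\begin{lemma}\label{lem-deg}
For any admissible data, every $a\in\cR$ has a block.
\end{lemma}
\begin{proof}
Let $r$ be the ramification index, and fix $q\neq a$. Choose a small disc $V$ around $x(a)$, whose preimage $U$ near $a$ has closure avoiding $q$ and meeting $D$ at most in $a$. Choose $\kappa$ outside $u(\overline U)$. Choose $q_1,\dots,q_r$ outside $\overline U$ whose Szeg\H{o} kernels form a basis of $x_*(\cL|_U)$ over $\overline V$. These properties persist for $x_\varepsilon$ with $\varepsilon$ small, except that the intersections with $D$ may move inside $U$. Let $\Psi^\varepsilon$ be the corresponding $r\times r$ matrix, and consider
\[
\varrho^\varepsilon=(L^\varepsilon-\kappa)^{-1},\qquad
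\frac{\det(\varrho^\varepsilon+\iota(1+\kappa\varrho^\varepsilon))}{\det(\varrho^\varepsilon+\iota(1+\kappa\varrho^\varepsilon))|_{\hbar=0}},\qquad
\psi^\varepsilon_q\,(\Psi^\varepsilon)^{-1}.
\]
By Proposition \ref{prop-limit}, these three quantities are holomorphic in $(x,\varepsilon)$ for $x$ near $\partial V$.

For generic $\varepsilon$ the data are simple. Lemmas \ref{lem-free} and \ref{lem-turn}, and the direct sum argument in the proof of Theorem \ref{th-main}, only use local data. They show that $\Psi^\varepsilon$ is regular at every point of $V$ and that $\psi^\varepsilon_q$ is a holomorphic combination of its rows. By Lemma \ref{lem-res}, the three quantities then extend holomorphically to $V$.

By Cauchy's formula and continuity, they also extend for $\varepsilon=0$. The first gives (a), the second gives (b), and the third expresses $\psi_q$ in the rows of $\Psi^0$. Hence $\Psi^0$ is a block.
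\end{proof}

\begin{thebibliography}{99}\small
\bibitem{A1} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, ``Log topological recursion through the prism of $x-y$ swap'', arXiv:2312.16950.
\bibitem{A2} The same authors, ``Degenerate and irregular topological recursion'', arXiv:2408.02608.
\bibitem{A3} The same authors, ``KP integrability of non-perturbative differentials'', arXiv:2412.18592.
\bibitem{A4} The same authors, ``Blobbed topological recursion and KP integrability'', arXiv:2505.03545.
\bibitem{Be} A.~Beauville, ``Jacobiennes des courbes spectrales et syst\`emes hamiltoniens compl\`etement int\'egrables'', \emph{Acta Math.} 164, 1990.
\bibitem{BoE} G.~Borot, B.~Eynard, ``Geometry of spectral curves and all order dispersive integrable system'', \emph{SIGMA} 8, 2012.
\bibitem{BEO} G.~Borot, B.~Eynard, N.~Orantin, ``Abstract loop equations, topological recursion and new applications'', \emph{Commun. Number Theory Phys.} 9, 2015.
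\bibitem{BE} V.~Bouchard, B.~Eynard, ``Reconstructing WKB from topological recursion'', \emph{J. \'Ec. polytech. Math.} 4, 2017.
\bibitem{CNST} W.~Chaimanowong, P.~Norbury, M.~Swaddle, M.~Tavakol, ``Airy structures and deformations of curves in surfaces'', arXiv:2012.00254.
\bibitem{EG} B.~Eynard, E.~Garcia-Failde, ``From topological recursion to wave functions and PDEs quantizing hyperelliptic curves'', \emph{Forum Math. Sigma} 11, 2023.
\bibitem{EGMO} B.~Eynard, E.~Garcia-Failde, O.~Marchal, N.~Orantin, ``Quantization of classical spectral curves via topological recursion'', arXiv:2106.04339.
\bibitem{EM} B.~Eynard, M.~Mari\~no, ``A holomorphic and background independent partition function for matrix models and topological strings'', \emph{J. Geom. Phys.} 61, 2011.
\bibitem{EO} B.~Eynard, N.~Orantin, ``Invariants of algebraic curves and topological expansion'', \emph{Commun. Number Theory Phys.} 1, 2007.
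\bibitem{GZ} S.~Guo, Q.~Zhang, ``Canonical quantum curve I'', arXiv:2611.00997.
\bibitem{HS} A.~Hock, S.~Shadrin, ``Colored Jones polynomial of figure eight knot and non-perturbative topological recursion'', arXiv:2611.34110.
\bibitem{Iw} K.~Iwaki, ``2-parameter $\tau$-function for the first Painlev\'e equation: topological recursion and direct monodromy problem via exact WKB analysis'', \emph{Commun. Math. Phys.} 377, 2020.
\bibitem{KS} M.~Kontsevich, Y.~Soibelman, ``Airy structures and symplectic geometry of topological recursion'', arXiv:1701.09137.
\bibitem{MO} O.~Marchal, N.~Orantin, ``Quantization of hyper-elliptic curves from isomonodromic systems and topological recursion'', arXiv:1911.07739.
\bibitem{OR} C.~M.~Ormerod, E.~M.~Rains, ``An elliptic Garnier system'', arXiv:1607.07831.
\bibitem{R1} E.~M.~Rains, ``Generalized Hitchin systems on rational surfaces'', arXiv:1307.4033.
\bibitem{R2} E.~M.~Rains, ``The (noncommutative) geometry of difference equations'', arXiv:2504.16187.
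\bibitem{Sa} H.~Sakai, ``Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations'', \emph{Commun. Math. Phys.} 220, 2001.
\end{thebibliography}
\end{document}
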